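\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\def\e{\varepsilon}\def\L{\Lambda}\def\om{\omega}\def\ka{\kappa}\def\si{\sigma}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}\def\KK{\mathcal K}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{KAM tori in the thermodynamic limit and failure of the ergodic hypothesis for anharmonic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a lattice of $N$ classical rotors or anharmonic oscillators, in any dimension, with a finite range coupling of strength $\e$. We prove that for $\e$ below a threshold independent of $N$, invariant tori of maximal dimension fill a fraction at least $\exp(-\e^bN)$ of phase space, with $b>0$ an absolute constant. The infinite lattice therefore has almost periodic motions with positive and bounded energy at every site. It also has translation invariant stationary states of finite entropy per site which are not mixtures of Gibbs states, so the ergodic hypothesis of the theory of hydrodynamic limits is false for the rotor, $\phi^4$ and nonlinear Schr\"odinger lattices. The proof is a multiscale analysis in the size of the small divisors, in which the non resonant terms are shown to be irrelevant by means of a fractional norm.
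\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Kolmogorov, Arnold and Moser \cite{K,A,Mo} showed that a weak coupling does not make a finite set of anharmonic oscillators ergodic: most initial data still move quasi-periodically on invariant tori. The admissible coupling, however, tends to zero as the number $N$ of oscillators grows.

Whether anything is left of this theorem in the {\it thermodynamic limit}, with the coupling and the energy per site fixed, is an old question. It bears on the foundations of statistical mechanics. The derivation of hydrodynamics from Hamilton's equations by the relative entropy method \cite{OVY} rests on the {\it ergodic hypothesis} for infinite systems: the only translation invariant stationary states with finite entropy per site are mixtures of Gibbs states. The hypothesis has been proved when a conservative noise is added to the dynamics \cite{OVY,FFL}. It fails for integrable systems such as the harmonic and Toda chains, and has been expected to hold in the absence of further conservation laws.

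In this paper we consider oscillators on a $d$-dimensional lattice with a finite range interaction. For chains, Wayne \cite{W} obtained tori for couplings below an inverse power of $N$. On the infinite lattice, tori of full dimension were constructed by Fr\"ohlich, Spencer and Wayne \cite{FSW} and by P\"oschel \cite{P} with amplitudes decaying in space, by Chierchia and Perfetti \cite{CP} with rapidly growing frequencies, and by Dolgopyat, Fayad and Paradela \cite{DFP} with decaying masses. The tori of \cite{FLS} have a sparse set of excited sites, and those known for Hamiltonian PDE \cite{Bo,BGR} again have decaying amplitudes. None of these has a finite and positive energy density. In that regime, De Roeck and Huveneers \cite{DH} proved that energy transport is slower than any power of the coupling, on time scales given by arbitrary inverse powers of it. To our knowledge, even a single maximal torus with bounded frequencies was not known to exist at a coupling independent of $N$.

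More is known for quantum systems. Mastropietro \cite{Ma} controlled a small divisor problem uniformly in the volume, for the ground state of interacting fermions in a quasi-periodic potential. His method slices the expansion according to the size of the divisors and renormalizes only the resonant terms. The non resonant terms that survive to a low scale are irrelevant, because they can only arise at high order. Our analysis of the classical problem is likewise organized by the size of the divisors, with the non resonant terms controlled by a fractional norm. The closest analogue of our measure estimate is due to De Roeck, Giacomin, Hannani and Huveneers \cite{DGHH}, see also \cite{H,SS}. Building on \cite{I}, they diagonalize a disordered quantum spin chain on a set of random fields whose probability is exponentially small in the length, with a small rate.

In informal terms our result is the following.
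\vskip.3cm
{\it For a weak coupling $\e$, independent of $N$, KAM tori fill a fraction at least $\exp(-\e^bN)$ of phase space. In the infinite volume limit they carry stationary states with finite entropy per site which are not mixtures of Gibbs states.}
\vskip.3cm
An exponential law in $N$ for the probability of regular motion was seen numerically in \cite{FMV,PF}; for rotors we also prove an exponential upper bound. Since the tori are rare, the result does not conflict with chaos or normal transport in a Gibbs state. But an exponentially small set costs only a finite entropy per site, and this is enough to violate the ergodic hypothesis.

\subsection{The model}

Let $\L$ be a subset of $\Z^d$ or a $d$-dimensional discrete torus, with the sup distance $|x-y|$, and let $N=|\L|$. Each site carries an action $I_x$ in a compact interval $J_x$ and an angle $\theta_x\in\T=\R/2\pi\Z$. We call $\lambda$ the normalized Lebesgue measure on $X_\L=\prod_{x\in\L}(J_x\times\T)$. The Hamiltonian is
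\begin{equation}
H(I,\theta)=\sum_{x\in\L}h_x(I_x)+\e\sum_{x\in\L}f_x(I,\theta),\qquad \dot\theta=\partial_IH,\quad \dot I=-\partial_\theta H. \label{H}
\end{equation}
We assume that, for some $R,M\ge1$ and $0<\rho\le1$:
\begin{enumerate}
\item[(A1)] $h_x$ is real analytic, $|h_x''|\le M$ in the complex $\rho$-neighbourhood of $J_x$, and $|h_x''|\ge 1/M$ on $J_x$.
\item[(A2)] $f_x$ depends only on the sites $y$ with $|y-x|\le R$. It is real analytic, and $|f_x|\le M$ when each $I_y$ is in the complex $\rho$-neighbourhood of $J_y$ and $|{\rm Im}\,\theta_y|\le\rho$.
\end{enumerate}
No disorder is required. The basic examples, with $\langle xy\rangle$ denoting nearest neighbours, are the rotor, $\phi^4$ and nonlinear Schr\"odinger lattices
\begin{align}
H&=\sum_x \tfrac12I_x^2-g\sum_{\langle xy\rangle}\cos(\theta_x-\theta_y),\label{rot}\\
H&=\sum_x\big(\tfrac12p_x^2+\tfrac{g_0}2u_x^2+\tfrac14u_x^4\big)+\tfrac g2\sum_{\langle xy\rangle}(u_x-u_y)^2,\label{phi}\\
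H&=\sum_x\big(V_x|z_x|^2+\tfrac12|z_x|^4\big)+g\sum_{\langle xy\rangle}(\bar z_xz_y+\bar z_yz_x).\label{nls}
\end{align}
Multiplying $I$, $u$ or $z$ by a large number $A$ and rescaling time replaces $g,g_0,V_x$ by $\e g,\e g_0,\e V_x$, with $\e=A^{-2}$. In \eqref{phi} we use the action-angle variables of $\frac12p^2+\frac14u^4$. In these $h_x$ is a multiple of $I^{4/3}$, and $u$ is $I^{1/3}$ times an analytic function of $\theta$. In \eqref{nls} we put $z=\sqrt I e^{-i\theta}$. Thus, for {\it any} values of the parameters, the three models at large amplitude have the form \eqref{H} with $J_x=[1,2]$ and $\e$ as small as we wish. The potential $V_x$ is arbitrary, since (A1) involves only $h_x''$.

\subsection{Main results}

We fix $b=1/200$ and $\mu=\rho/8$, and for $k\in\Z^\L$ we write $|k|=\sum_x|k_x|$. By a {\it KAM torus} we mean the image of a map
\[
\Gamma:\T^\L\to X_\L,\qquad \Gamma(\psi)=(I^*+v(\psi),\,\psi+w(\psi)),\qquad I^*\in\textstyle\prod_xJ_x,
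\]
such that, for some $\om\in\R^\L$:
\begin{enumerate}
\item[(T1)] $t\mapsto\Gamma(\psi+\om t)$ solves the equations of motion for every $\psi$.
\item[(T2)] $|v_x|$, $|w_x|$ and $|\om_x-h_x'(I_x^*)|$ are at most $\sqrt\e$, and
\[
|v_x(\psi)-v_x(\psi')|+|w_x(\psi)-w_x(\psi')|\le\sqrt\e\,\sup_ye^{-\mu|x-y|}|\psi_y-\psi_y'|.
\]
\item[(T3)] $|k\cdot\om|\ge\e^{2^n}$ for every finitely supported $k\ne0$, where $n=|k|+\diam\supp k$.
\end{enumerate}
By (T2) and the contraction principle, a KAM torus is a graph over all the angles. By (T3) each of its orbits is dense in it.

\begin{theorem}\label{t1}
There is $\e_0>0$, depending only on $d,R,M,\rho$, with the following property. Let $\L$ be finite, assume (A1), (A2), and let $0<\e\le\e_0$ and $|J_x|\ge\e^b$ for all $x$. Then there is a compact set $\KK\subset X_\L$ which is a union of real analytic Lagrangian KAM tori and satisfies
\begin{equation}
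\lambda(\KK)\ge\exp(-\e^bN).\label{main}
\end{equation}
\end{theorem}

We denote by $S(\cdot|\cdot)$ the relative entropy and by $\nu_B$ the marginal of a measure $\nu$ on the sites of $B$.

\begin{theorem}\label{t2}
Let $\L=\Z^d$, under the same assumptions on $H$, $\e$ and $J_x$. Then KAM tori exist. If $J_x,h_x,f_x$ are translation invariant, there is a probability measure $\nu$ on $X_{\Z^d}$, invariant under translations and under the dynamics, such that every point of its support lies on a KAM torus and
\begin{equation}
S(\nu_B|\lambda_B)\le\e^b|B|\qquad\text{for every cube }B.\label{ent}
\end{equation}
\end{theorem}

In the next statement a Gibbs state is any solution of the DLR equations at a positive temperature, with arbitrary chemical potentials for the other conserved quantities.

\begin{corollary}\label{c1}
In every dimension and for all $g,g_0$, each of the lattices \eqref{rot}, \eqref{phi} and \eqref{nls} (with $V_x=0$) has a translation invariant stationary state, with bounded energy at each site and finite entropy per site, which is not a mixture of Gibbs states.
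\end{corollary}

Finally, the exponential dependence on $N$ cannot be removed.

\begin{theorem}\label{t3}
Consider \eqref{rot} on a discrete torus $(\Z/L\Z)^d$, with $g=\e>0$ small. Let $\pi_N$ be the (outer) probability, in the Gibbs measure at unit temperature, of the union of all invariant $C^1$ Lagrangian graphs. There are $C=C(d)$ and $c_1=c_1(d,\e)>0$ such that, for all large $N$,
\[
e^{-C\e^bN}\le\pi_N\le e^{-c_1N}.
\]
\end{theorem}

On a KAM torus $|I_x(t)-I_x(0)|\le2\sqrt\e$ for all sites and all times. As the intervals $J_x$ can be short and can vary with $x$, any profile of actions is kept for ever, up to an error $\e^b$, by some solution. For \eqref{nls} this gives almost periodic solutions with non decaying amplitudes in every potential, whether random, quasi-periodic or zero. The set of frequencies we obtain depends on the Hamiltonian, and we have not tried to optimize $b$ or $\e_0$. The Fermi--Pasta--Ulam chain and particle fluids are not of the form \eqref{H}, and we prove nothing about them.

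\subsection{Perturbative expansion and small divisors}

We first describe the difficulty; this subsection is not used in the proofs. A term of order $n$ in the Lindstedt series of a torus is a tree with $n$ vertices, localized in a connected region, whose lines carry divisors $k\cdot\om$. If the frequencies are bounded, two of the $2^n$ subset sums of $n$ neighbouring frequencies differ by $O(n2^{-n})$. Hence {\it no} bounded sequence of frequencies satisfies a Diophantine or Bryuno condition uniformly in the volume. A tree contains about $\log n$ nested levels of subtrees, and a worst case estimate loses a factor $C^n$ at each level.

In Lemmas 2.1--2.3 of \cite{Ma}, a non resonant term whose divisors have size $\delta$ must have order at least a negative power of $\delta$. Each scale can then be given a summable share of the smallness of the vertices, and this share beats any power of $\delta$. Here a divisor $\delta$ forces only an order $\log(1/\delta)$. The whole smallness of the vertices then yields a fixed large power of $\delta$, and a summable share of it is useless.

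We obtain this large power at every scale by measuring a perturbation with $\sum_k|P_k|^s$, where $s$ is small. Suppose that the actions range over a box of side $r$. A given mode $k$ has $|k\cdot\om|<\delta$ with probability $O(\delta/r)$. On average, such modes therefore carry a fraction $\delta/r$ of the sum, which is a factor $(\delta/r)^{1/s}$ in amplitude. The sum is submultiplicative, so the same $s$ serves at the next scale. The Lov\'asz local lemma makes the estimate hold at all sites at once, at a price exponential in $N$.

Fractional powers of small divisors come from the work of Aizenman and Molchanov \cite{AM}, and were used for many-body systems in \cite{I}. In place of a tree expansion we use canonical transformations on shrinking domains of actions, as in Arnold's proof \cite{A}.

\section{Proof of Theorem 1.1}

Throughout this section
\[
s=1/100,\qquad c=2^{-1/s},
\]
and $C$ denotes constants depending only on $d,R,M,\rho$. The only property of $\L$ that we use is that a ball of radius $n$ has at most $(2n+1)^d$ points.

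\subsection{Fractional norms}

A {\it frame} is a triple $(a,r,\si)$ with $a\in\R^\L$, $0<r\le1$ and $\rho/4\le\si\le\rho/2$. We expand functions as
\[
F=\sum_\alpha F_\alpha e_\alpha,\qquad e_\alpha=(I-a)^me^{ik\cdot\theta},\qquad \alpha=(m,k)\in\Z_{\ge0}^\L\times\Z^\L .
\]
Let $\supp\alpha$ be the set of $y$ with $(m_y,k_y)\neq(0,0)$. The size of $\alpha$ and the norm of $F$, seen from the site $x$, are
\begin{equation}
n_x(\alpha)=|m|+|k|+\diam(\supp\alpha\cup\{x\}),\qquad
|F|_x=\sum_\alpha\Big(|F_\alpha|\,r^{|m|}e^{\si n_x(\alpha)}\Big)^s .\label{norm}
\end{equation}
We have $|F+G|_x\le|F|_x+|G|_x$ and $|tF|_x=|t|^s|F|_x$, and $|F-G|_x$ is a complete metric. An extensive function will always come with a decomposition $F=\sum_xF_x$, and we set $\|F\|=\max_x|F_x|_x$.

The diameter of the union of two intersecting sets is at most the sum of their diameters. This gives $|FG|_x\le|F|_x|G|_x$. For the same reason, if $\alpha=(m,k)$, $m'\le m$ and $y_1,\dots,y_p\in\supp\alpha$, then
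\begin{equation}
|e_{(m',k)}G_1\cdots G_p|_x\le\Big(r^{|m'|}e^{\si n_x(\alpha)}\Big)^s\prod_{i=1}^p|G_i|_{y_i}.\label{prod}
\end{equation}

The norm also controls values. Since $s<1$, we have $\sum_\alpha|F_\alpha|r^{|m|}e^{\si n_x(\alpha)}\le|F|_x^{1/s}$. Using $\mu\le\si/2$ and $ne^{\si n/2}\le Ce^{\si n}$, we get
\begin{equation}
|F|+\sum_ye^{\mu|x-y|}\big(r|\partial_{I_y}F|+|\partial_{\theta_y}F|\big)\le C|F|_x^{1/s}\label{sup}
\end{equation}
on the complex domain $D(a,r,\si)=\{|I-a|_\infty\le r,\ |{\rm Im}\,\theta|_\infty\le\si/2\}$. All the rearrangements of series below are absolutely convergent on these domains.

\begin{lemma}\label{l1}
Let unprimed norms refer to a frame $(a,r,\si)$ and primed norms to a frame $(a,r,\si-\ka)$, with $\ka>0$. Let $0<\tau\le s\ka/4$.

(i) If $F=\sum_xF_x$, then $|\partial_{\theta_y}F|'_y+r^s|\partial_{I_y}F|'_y\le C\ka^{-d-1}\|F\|$.

(ii) If $|\xi_y|'_y\le\tau r^s$ for all $y$, then
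\begin{align*}
|F(I+\xi,\theta)-F|'_x&\le C\ka^{-1}\tau|F|_x,\\
|F(I+\xi,\theta)-F-\xi\cdot\partial_IF|'_x&\le C\ka^{-2}\tau^2|F|_x .
\end{align*}

(iii) If $|\eta_y|'_y,|\tilde\eta_y|'_y\le\tau$ for all $y$, then $|F(I,\theta+\eta)|'_x\le|F|_x$ and
\[
|F(I,\theta+\eta)-F(I,\theta+\tilde\eta)|'_x\le C\ka^{-1}|F|_x\max_y|\eta_y-\tilde\eta_y|'_y .
\]
\end{lemma}

\begin{proof}
We treat one monomial $e_\alpha$ at a time and write $n=n_x(\alpha)$.

(i) A monomial of $F_x$ contributes only if $y\in\supp\alpha$, and then $n\ge|x-y|$. Its derivative is a monomial whose size seen from $y$ is at most $n$, multiplied by a number of modulus at most $n$. In the case of $\partial_{I_y}$ one power of $r$ is lost. Now $(ne^{-\ka n})^s\le\ka^{-1}e^{-s\ka|x-y|/2}$, and the sum of this over $x$ is at most $C\ka^{-d-1}$.

(ii) Expand $(I-a+\xi)^m$ as a product of $|m|\le n$ binomials. There are at most $\binom np$ terms with $p$ factors $\xi_y$. By \eqref{prod}, each contributes at most $\tau^pe^{-s\ka n}|e_\alpha|_x$. For $p_0=1,2$,
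\[
e^{-s\ka n}\sum_{p\ge p_0}\binom np\tau^p\le(n\tau)^{p_0}e^{(\tau-s\ka)n}\le C(\tau/\ka)^{p_0}.
\]

(iii) The function $e^{ik\cdot\eta}$ is a product of $|k|\le n$ factors $e^{\pm i\eta_y}$ with $y\in\supp\alpha$. The exponential series gives
\[
|e^{\pm i\eta_y}|'_y\le(1-\tau)^{-1}\le e^{2\tau},\qquad
|e^{\pm i\eta_y}-e^{\pm i\tilde\eta_y}|'_y\le\sum_{p\ge1}p\tau^{p-1}|\eta_y-\tilde\eta_y|'_y\le2|\eta_y-\tilde\eta_y|'_y .
\]
The first claim follows from \eqref{prod} and $e^{(2\tau-s\ka)n}\le1$. For the second we change one factor at a time and use $2ne^{(2\tau-s\ka)n}\le C/\ka$.
\end{proof}

\begin{lemma}\label{l2}
Let $|a'-a|_\infty\le cr$ and $r'\le cr$. Passing from the frame $(a,r,\si)$ to the frame $(a',r',\si)$ does not increase $|F|_x$. The part of $F$ of degree at least two in $I-a'$ has new norm at most $4(r'/r)^{2s}$ times the old norm of $F$.
\end{lemma}

\begin{proof}
Substitute $I-a=(I-a')+(a'-a)$ in each monomial. This preserves $k$ and does not increase $n_x$. Since $(cr)^s+(cr)^s=r^s$, the norm in the frame $(a',cr,\si)$ is at most the old one. Reducing the radius from $cr$ to $r'$ multiplies the contribution of a monomial of degree $p$ by $(r'/cr)^{ps}$.
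\end{proof}

\subsection{Multiscale decomposition}

The scales are
\begin{equation}
r_0=\e^{1/21},\quad r_{j+1}=r_j^{3/2},\quad \delta_j=r_j^{5/4},\quad
\ka_j=\frac{2^{-j}\rho}{24},\quad K_j=\frac{11}{\ka_j}\log\frac1{r_j},\label{scales}
\end{equation}
and $\si_0=\rho/2$, $\si_{j+1}=\si_j-3\ka_j$, so that $\si_j>\rho/4$. Note that $\log(1/r_j)=(3/2)^j\log(1/r_0)$. Hence, given $C$ and $t>0$, for $\e_0$ small enough
\begin{equation}
C\big(5^j\ka_j^{-1}K_j\big)^C\le r_j^{-t},\qquad \big(2(2j+1)^d+1\big)^j\le r_j^{-t}\qquad\text{for all }j\ge0.\label{abs}
\end{equation}
We use finitely many inequalities of this kind, and they determine $\e_0$.

Put $h^0(I)=\sum_xh_x(I_x)$. A {\it cell of scale $j$} consists of:
\begin{itemize}
\item a point $a\in\prod_xJ_x$;
\item a closed box $Q\subset\prod_xJ_x$, contained in $\{|I-a|_\infty\le cr_j\}$, with sides of length at least $cr_j/4$;
\item a real analytic {\it effective Hamiltonian} $h(I)+P(I,\theta)$ on $D_j=D(a,r_j,\si_j)$.
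\end{itemize}
We require the following, with norms in the frame $(a,r_j,\si_j)$.
\begin{enumerate}
\item[(H1)] $P=\sum_xP_x$ and $\|P\|\le r_j^{20s}$.
\item[(H2)] $h$ is an affine function plus $q=\sum_xq_x(I)$, with $\|q\|\le C_05^jr_j^{2s}$. Each $q_x$ has only terms of degree at least two, and depends only on sites within distance $K_j$ of $x$.
\item[(H3)] On $D_j$ we have $\max_y\sum_z|\partial_{I_y}\partial_{I_z}(h-h^0)|\le\sum_{i<j}r_i$.
\end{enumerate}
Here $C_0\ge1$ is a constant fixed in the next paragraph. The right side of (H3) is less than $1/(2M)$.

To define the cells of scale $0$, divide each $J_x$ into equal intervals of length between $cr_0/2$ and $cr_0$. This is possible because $|J_x|\ge\e^b\ge r_0$. For each of the resulting boxes $Q$ let $a$ be its centre, $h=h^0$ and $P_x=\e f_x$. By Cauchy's estimates, the coefficient of $e_\alpha$ in $f_x$ is at most $M\rho^{-|m|}e^{-\rho|k|}$. As $f_x$ involves at most $(2R+1)^d$ sites, $\|P\|\le C\e^s\le r_0^{20s}$. Let $q_x$ be $h_x$ minus its Taylor polynomial of degree one at $a_x$. By (A1), $\|q\|\le C_0r_0^{2s}$ with $C_0$ depending only on $M,\rho$. Condition (H3) is trivial.

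In the next two subsections we fix a cell of scale $j$ and construct its descendants of scale $j+1$. We drop the index $j$ from $r,\delta,\ka,K,\si$, and write $r'=r^{3/2}$ and $\om(I)=\partial_Ih(I)$.

\subsection{The non resonant terms}

We call a monomial {\it resonant} if $k=0$ and {\it non resonant} otherwise. The non resonant terms with a divisor smaller than $\delta$ cannot be eliminated at this scale. We show that, for many values of the actions, they are already as small as the next scale requires.

Write $P_x=\sum_kP_{x,k}(I)e^{ik\cdot\theta}$ and set $W_{x,k}=|P_{x,k}e^{ik\cdot\theta}|_x$. These are numbers attached to the cell, and
\begin{equation}
\sum_kW_{x,k}=|P_x|_x\le r^{20s}.\label{W}
\end{equation}
Let $n_x(k)=n_x((0,k))$. A point $I\in Q$ is {\it admissible} if, for every $x\in\L$,
\begin{gather}
\sum_{k\ne0,\ n_x(k)\le K}W_{x,k}\,\mathbf 1\{|k\cdot\om(I)|<\delta\}\le r^{31s},\label{D1}\\
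|k\cdot\om(I)|\ge\delta\quad\text{for all }k\ne0\text{ with }n_x(k)\le j.\label{D2}
\end{gather}
Condition \eqref{D1} takes the place of a Diophantine condition. Condition \eqref{D2} serves only to obtain (T3).

We use the Lov\'asz local lemma \cite{EL} in the following form, which is Lemma 5.1.1 of \cite{AS} with all weights equal to $2p$. {\it Suppose that each of $N$ events has probability at most $p$ and is independent of the family of all the others, except at most $\Delta\ge1$ of them. If $4p\Delta\le1$, then with probability at least $(1-2p)^N$ none of them occurs.}

\begin{lemma}\label{l3}
The admissible points fill a fraction at least $(1-2r^{1/8})^N$ of $Q$.
\end{lemma}

\begin{proof}
Let $I$ be uniformly distributed in $Q$, so that its coordinates are independent. Given $k\ne0$, choose $y$ with $|k_y|$ maximal. By (A1) and (H3),
\[
|\partial_{I_y}(k\cdot\om)|=\Big|k_yh_y''(I_y)+\sum_zk_z\partial_{I_y}\partial_{I_z}(h-h^0)\Big|\ge\frac{|k_y|}{2M}\ge\frac1{2M}
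\]
on $Q$. Integrating first over $I_y$, we get
\[
{\rm Prob}\big(|k\cdot\om(I)|<\delta\big)\le\frac{4M\delta}{cr/4}\le Cr^{1/4}.
\]
By \eqref{W} and Markov's inequality, \eqref{D1} fails at $x$ with probability at most $Cr^{1/4-11s}=Cr^{0.14}$. By \eqref{abs}, the number of $k$ in \eqref{D2} is at most $(2(2j+1)^d+1)^j\le r^{-1/10}$. So the event $B_x$ that one of the two conditions fails at $x$ has probability at most $p=r^{1/8}$.

By (H2), $\om_z$ depends only on the sites within distance $2K$ of $z$. As $j\le K$, the event $B_x$ depends only on the sites within distance $3K$ of $x$. We can therefore take $\Delta=(12K+1)^d$, and $4p\Delta\le1$ by \eqref{abs}.
\end{proof}

\subsection{Renormalization and bounds for the effective Hamiltonian}

For a matrix $A$ made of $2\times2$ blocks $A_{xy}$ let $[A]=\max_x\sum_ye^{\mu|x-y|}\|A_{xy}\|$. This norm is submultiplicative.

\begin{lemma}\label{l4}
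Let $a'\in Q$ be admissible and let $D_{j+1}=D(a',r',\si_{j+1})$. There is a real analytic symplectic map $\Phi:D_{j+1}\to D_j$ with
\begin{equation}
|\Phi-{\rm id}|_\infty\le r^{16},\qquad [D\Phi-1]\le r^{15},\label{Phi}
\end{equation}
such that $(h+P)\circ\Phi=h'+P'$, where $h',P'$ satisfy (H1)--(H3) at scale $j+1$ with centre $a'$. Moreover $|\partial_I(h'-h)|_\infty\le r^{17}$ on $D_{j+1}$.
\end{lemma}

\begin{proof}
{\it Splitting of the perturbation.} Let $\om'=\om(a')$. In the old frame, write $P_x=P_x^{>}+Z_x+P_x^{<}+P_x^{\natural}$ as follows. The part $P_x^{>}$ contains the monomials with $n_x(\alpha)>K$. Among the others, $Z_x$ contains the resonant ones, $P_x^{<}$ those with $k\neq0$ and $|k\cdot\om'|<\delta$, and $P_x^{\natural}$ those with $|k\cdot\om'|\ge\delta$. The four parts are real.

Lowering $\si$ by $\ka$ multiplies the norm of $P^>$ by at most $e^{-s\ka K}=r^{11s}$. The norm of $P^<$ is bounded by \eqref{D1}, because $n_x(k)\le n_x(\alpha)$. From now on we expand around $a'$, and a superscript $(i)$ refers to the frame $(a',r',\si-i\ka)$. By Lemma \ref{l2},
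\begin{equation}
\|P^>\|^{(1)},\ \|P^<\|^{(0)}\le r^{31s},\qquad \|P\|^{(0)},\ \|Z\|^{(0)},\ \|P^\natural\|^{(0)}\le r^{20s}.\label{split}
\end{equation}
The monomials of $P^\natural$ still have $|k|\le K$ and $|k\cdot\om'|\ge\delta$. Let $\tilde q_x$ be the part of $q_x$ of degree at least two in $I-a'$. Then
\[
h=h(a')+\om'\cdot(I-a')+\tilde q,\qquad\|\tilde q\|^{(0)}\le4C_05^jr'^{2s}.
\]

{\it The homological equation.} We have $\om(I)=\om'+\Omega(I)$ with $\Omega=\partial_I\tilde q$. By Lemma \ref{l1}(i) and \eqref{abs},
\begin{equation}
K\delta^{-s}\max_y|\Omega_y|^{(1)}_y\le CK\ka^{-d-1}5^jr^{s/4}\le\tfrac12 .\label{Om}
\end{equation}
Define $\chi=\sum_x\chi_x$ by
\[
\chi_x=\sum_\alpha\frac{iP^\natural_{x,\alpha}\,e_\alpha}{k\cdot\om(I)}
=i\sum_\alpha P^\natural_{x,\alpha}\,e_\alpha\sum_{p\ge0}\frac{(-k\cdot\Omega)^p}{(k\cdot\om')^{p+1}} .
\]
This function is real and satisfies
\begin{equation}
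\om(I)\cdot\partial_\theta\chi=-P^\natural.\label{hom}
\end{equation}
The quantity $k\cdot\Omega$ is a sum of at most $K$ terms $\pm\Omega_y$ with $y\in\supp\alpha$. So \eqref{prod}, \eqref{split} and \eqref{Om} give
\[
\|\chi\|^{(1)}\le2\delta^{-s}r^{20s}=2r^{18.75s}.
\]
Set $\xi=\partial_\theta\chi$, $\zeta=\partial_I\chi$ and $\tau=r^{17s}$. By Lemma \ref{l1}(i) and \eqref{abs},
\begin{equation}
|\xi_y|^{(2)}_y\le\tau r'^s,\qquad|\zeta_y|^{(2)}_y\le\tau,\qquad\tau\le s\ka/4.\label{xi}
\end{equation}

{\it The canonical transformation.} By Lemma \ref{l1}(iii), the map $\eta\mapsto-\zeta(I,\theta+\eta)$ preserves the set of real $\eta$ with $\max_y|\eta_y|_y^{(3)}\le\tau$, and its Lipschitz constant there is at most $C\tau/\ka<1$. Let $\eta$ be its fixed point, and put
\[
\Phi(I,\theta)=\big(I+\xi(I,\vartheta),\,\vartheta\big),\qquad\vartheta=\theta+\eta(I,\theta).
\]
Since $\theta=\vartheta+\partial_I\chi(I,\vartheta)$, this is the symplectic map with generating function $I\cdot\vartheta+\chi(I,\vartheta)$. By Lemma \ref{l1}(iii), both components of $\Phi-{\rm id}$ at the site $y$ have norm $|\cdot|_y^{(3)}$ at most $\tau$. Then \eqref{sup} gives $|\Phi-{\rm id}|_\infty\le Cr^{17}$ and $[D\Phi-1]\le Cr^{17}/r'$, which imply \eqref{Phi}. As $cr+r'+r^{16}\le r$ and $r^{16}\le\ka$, the map $\Phi$ sends $D_{j+1}$ into $D_j$.

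{\it The new perturbation.} By \eqref{hom}, $(h+P)(I+\xi(I,\vartheta),\vartheta)=h(I)+Z(I)+\sum_xG_x(I,\vartheta)$, where
\[
G_x=P_x^>+P_x^<+\big(\tilde q_x(I+\xi)-\tilde q_x-\xi\cdot\partial_I\tilde q_x\big)+\big(P_x(I+\xi,\vartheta)-P_x\big).
\]
By \eqref{split}, \eqref{xi} and Lemma \ref{l1}(ii),
\[
\|G\|^{(2)}\le2r^{31s}+C\ka^{-2}5^jr^{34s}+C\ka^{-1}r^{37s}\le r^{30s}=r'^{20s}.
\]
We put $P'_x(I,\theta)=G_x(I,\theta+\eta)$. Lemma \ref{l1}(iii) gives $\|P'\|^{(3)}\le r'^{20s}$, which is (H1).

{\it The resonant terms.} They renormalize the integrable part: $h'=h+Z$. Let $q'_x$ be $\tilde q_x$ plus the part of $Z_x$ of degree at least two. It depends only on sites within distance $K\le K_{j+1}$ of $x$, and
\[
\|q'\|^{(3)}\le4C_05^jr'^{2s}+r^{20s}\le C_05^{j+1}r'^{2s},
\]
which is (H2). Finally, $|\partial_{I_y}Z|_y^{(1)}\le r^{18s}$ by Lemma \ref{l1}(i). By \eqref{sup}, on $D_{j+1}$ we have $|\partial_{I_y}Z|\le r^{17}$ and $\sum_z|\partial_{I_z}\partial_{I_y}Z|\le Cr^{18}/r'\le r$. This gives the last claim and (H3).
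\end{proof}

We can now define the descendants of the cell. Divide each side of $Q$ into equal intervals of length between $cr'/2$ and $cr'$. Keep those of the resulting boxes $\hat Q$ that contain an admissible point. In each of them choose one such point $a'$, and apply Lemma \ref{l4}. Let $Q'$ be obtained from $\hat Q$ by removing an interval of length $r^2$ at both ends of every side. Then $(a',Q',h'+P')$ is a cell of scale $j+1$.

By \eqref{Phi}, $\Phi$ is injective on $Q'\times\T^\L$ and maps it into $({\rm int}\,\hat Q)\times\T^\L$. The images of different descendants are therefore disjoint subsets of $Q\times\T^\L$. Each side of $\hat Q$ has lost a fraction at most $4r^{1/2}/c\le r^{1/8}$ of its length, so Lemma \ref{l3} gives
\begin{equation}
\sum_{\rm descendants}|Q'|\ge(1-r^{1/8})^N(1-2r^{1/8})^N|Q|\ge e^{-4r^{1/8}N}|Q|.\label{vol}
\end{equation}

\subsection{The invariant tori}

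To a cell of scale $j$ we attach the composition $\Psi_j=\Phi_0\circ\dots\circ\Phi_{j-1}$ of the maps along its line of ancestors, so that its effective Hamiltonian is $H\circ\Psi_j=h^{(j)}+P^{(j)}$. Let $\KK_j$ be the union of the sets $\Psi_j(Q\times\T^\L)$ over the finitely many cells of scale $j$. The sets $\KK_j$ are compact and decreasing, with $\KK_0=X_\L$, and for $j\ge1$ the union is disjoint. Symplectic maps preserve volume, so by \eqref{vol} the set $\KK=\bigcap_j\KK_j$ satisfies
\[
\lambda(\KK)\ge\exp\Big(-4N\sum_jr_j^{1/8}\Big)\ge\exp(-8\e^{1/168}N)\ge\exp(-\e^bN).
\]

It remains to show that $\KK$ is a union of KAM tori. Fix an infinite line of cells, with centres $a_j$ and boxes $Q_j$. As $|a_{j+1}-a_j|_\infty\le r_j$, the centres converge to a point $I^*$. By \eqref{Phi}, on $D_j$
\begin{equation}
|\Psi_j-{\rm id}|_\infty\le2r_0^{16},\qquad[D\Psi_j-1]\le2r_0^{15}=2\e^{5/7}.\label{Psi}
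\end{equation}
Put $\Gamma_j(\psi)=\Psi_j(a_j,\psi)$ for $|{\rm Im}\,\psi|_\infty\le\rho/8$. Since $\Gamma_{j+1}(\psi)=\Psi_j(\Phi_j(a_{j+1},\psi))$ and $D_j$ is convex, we have $|\Gamma_{j+1}-\Gamma_j|_\infty\le Cr_j$. Hence $\Gamma_j$ converges uniformly to a real analytic map $\Gamma$, and its derivatives converge for real $\psi$. Each $\Gamma_j$ is Lagrangian, and so is $\Gamma$.

Let $\om^{(j)}=\partial_Ih^{(j)}(a_{j+1})$. By (A1), (H3) and the last claim of Lemma \ref{l4},
\[
|\om^{(j+1)}-\om^{(j)}|_\infty\le Cr_{j+1}.
\]
So $\om^{(j)}$ converges to some $\om$, with $|\om-\om^{(j)}|_\infty\le Cr_{j+1}$ and $|\om_x-h_x'(I_x^*)|\le\sum_jr_j^{17}$. Together with \eqref{Psi}, this proves (T2).

Given $k\ne0$, apply \eqref{D2} with $x\in\supp k$ at the scale $n=|k|+\diam\supp k$. We get
\[
|k\cdot\om|\ge\delta_n-Cnr_{n+1}\ge\delta_n/2\ge\e^{2^n},
\]
which is (T3).

Let $\mathcal X_H$ denote the Hamiltonian vector field. As $\Psi_j$ is symplectic,
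\[
\mathcal X_H(\Gamma_j(\psi))=D\Psi_j(a_j,\psi)\,\mathcal X_{h^{(j)}+P^{(j)}}(a_j,\psi).
\]
By (H1), Lemma \ref{l1}(i) and \eqref{sup}, the last vector tends to $(0,\om)$. In the limit $\mathcal X_H\circ\Gamma=(\om\cdot\partial_\psi)\Gamma$, which is (T1).

Finally, the decreasing compact sets $\Psi_j(Q_j\times\T^\L)$ are within Hausdorff distance $Cr_j$ of $\Gamma(\T^\L)$, so their intersection is $\Gamma(\T^\L)$. By disjointness, every point of $\KK$ belongs to such an intersection. This proves Theorem \ref{t1}. \qed

\section{Proof of the other results}

\subsection{The infinite volume limit}

Let $\L_L=[-L,L]^d\cap\Z^d$. We put on it either free boundary conditions, by dropping the $f_x$ that involve sites outside $\L_L$, or, in the translation invariant case, periodic ones. Theorem \ref{t1} applies in both cases.

\begin{lemma}\label{l5}
Any sequence $\Gamma^L$ of KAM tori on $\L_L$, with $L\to\infty$, has a subsequence converging to a KAM torus on $\Z^d$, each component converging uniformly on $\T^{\Z^d}$.
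\end{lemma}

\begin{proof}
Regard $v_x^L,w_x^L$ as functions on the compact space $\T^{\Z^d}$. They satisfy (T2) with the distance of $\Z^d$, up to an error $O(e^{-\mu(L-|x|)})$ in the periodic case. For fixed $x$ they are therefore bounded and equicontinuous, and $I_x^{*L}$ and $\om_x^L$ are bounded. The Arzel\`a--Ascoli theorem and a diagonal argument give a convergent subsequence. Conditions (T2) and (T3) pass to the limit. So does the integral form of (T1), because the equation at each site involves finitely many components.
\end{proof}

\noindent{\it Proof of Theorem \ref{t2}.} Existence of KAM tori follows from Theorem \ref{t1} and Lemma \ref{l5}.

In the translation invariant case we use periodic boundary conditions. Let $\nu^L$ be the measure $\lambda(\,\cdot\,|\KK)$ averaged over the translations of $\L_L$. It is invariant under the dynamics by Liouville's theorem, and its support is a union of KAM tori. By \eqref{main} and convexity, $S(\nu^L|\lambda)\le\e^b|\L_L|$. Relative entropy with respect to a product measure is superadditive over disjoint sets of sites. So for a cube $B$ of side $\ell$,
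\[
\lfloor(2L+1)/\ell\rfloor^d\,S(\nu^L_B|\lambda_B)\le\e^b(2L+1)^d .
\]
Extend configurations periodically to $\Z^d$, and let $\nu$ be a weak limit point of $\nu^L$ on the compact space $X_{\Z^d}$. It is translation invariant, and \eqref{ent} follows by lower semicontinuity.

Each point of the support of $\nu$ is, along a subsequence, a limit of points $\Gamma^L(\psi^L)$ of the supports of $\nu^L$. By Lemma \ref{l5} and the compactness of $\T^{\Z^d}$, it lies on a KAM torus.

The vector field is Lipschitz on $X_{\Z^d}$ for the metric $\sup_xe^{-|x|}{\rm dist}(z_x,z'_x)$, which induces the product topology. By Gronwall's inequality, solutions that stay in $X_{\Z^d}$ for all times are unique and depend continuously on their initial data, and these data form a closed set $Y$. The measures $\nu^L$ are invariant for this continuous flow on $Y$, and hence so is $\nu$. \qed

\medskip
\noindent{\it Proof of Corollary \ref{c1}.} Apply Theorem \ref{t2} after the scaling of \S1.2, with $A$ large and $J_x=[1,2]$. The change of variables multiplies the Lebesgue measure at each site by a constant. So $\nu$ has finite entropy per site by \eqref{ent}, and under $\nu$ the variables at the origin lie in a fixed compact set. In a Gibbs state, the conditional law of these variables has a strictly positive density on the whole single site phase space. Every mixture of Gibbs states therefore charges the complement of that compact set, and differs from $\nu$. \qed

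\subsection{The probability of regular motion for rotors}

\noindent{\it Proof of Theorem \ref{t3}.} For the lower bound, divide $\R$ into intervals of length $\e^b$ and apply Theorem \ref{t1} to every product of such intervals. The constants $R,M,\rho$ are the same for all these boxes. The Gibbs density is at least $e^{-2d\e N}$ times the product of standard Gaussian densities in the actions and uniform densities in the angles. The lower Riemann sum of the Gaussian density over our intervals is at least $1-C\e^b$. Hence
\[
\pi_N\ge e^{-2d\e N}(1-C\e^b)^Ne^{-\e^bN}.
\]

For the upper bound we use the standard variational criterion of converse KAM theory \cite{MMS}. An invariant Lagrangian graph has the form $I=\partial U(\theta)$, with $U$ defined on $\R^\L$, and $H$ equals a constant $E$ on it. The Lagrangian is then $\frac12|\dot\theta-\partial U|^2+\frac d{dt}U-E$, so orbits on the graph minimize the action among paths with the same ends. Take $T=2\pi/\sqrt\e$ and vary only $\theta_x$, in the direction $\phi(t)=\sin(\pi t/T)$. The second variation is
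\[
\int_0^T\Big(\dot\phi^2-\e\phi^2\sum_{y:\langle xy\rangle}\cos(\theta_x-\theta_y)\Big)dt .
\]
Suppose that $|\theta_y(t)|\le\frac12$ for $|y-x|\le1$ and $0\le t\le T$. Then all the cosines exceed $\frac12$, and the second variation is at most $(\frac14-d)\e\int_0^T\phi^2<0$. Such an orbit lies on no invariant Lagrangian graph.

Let $E_x$ be the event that $|\theta_y(0)|,|I_y(0)|\le\gamma$ for all $|y-x|\le n$, and put $m_i(t)=\max_{|y-x|\le i}|\theta_y(t)|$. On $E_x$, for $t\le T$ and $i<n$, the equations of motion give
\[
m_n(t)\le\gamma(1+T)+d\e T^2,\qquad m_i(t)\le\gamma(1+T)+4d\e\int_0^t(t-t')\,m_{i+1}(t')\,dt' .
\]
Since $\e T^2=4\pi^2$, iteration yields $m_1(t)\le C\gamma(1+T)+C^n/(2n-2)!$. This is at most $\frac12$ for suitable $n$ and $\gamma$ depending only on $d$ and $\e$. Therefore none of the events $E_x$ occurs on an invariant Lagrangian graph.

Conditionally on the sites outside its cube, $E_x$ has Gibbs probability at least some $p(d,\e)>0$. Using $\lfloor L/(2n+1)\rfloor^d$ disjoint cubes we obtain $\pi_N\le(1-p)^{\lfloor L/(2n+1)\rfloor^d}$, which is at most $e^{-c_1N}$ for large $N$. \qed

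\end{document}
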